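\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Absence of invariant line fields]{On the absence of invariant line fields of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational function carrying a measurable invariant line field on its Julia set is a flexible Latt\`es map. In particular, the line fields which Levin describes by means of the Ruelle--Thurston operator do not exist, and hyperbolic maps are dense. The proof compares the number of critical values of an iterate with the length of an orbit.
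\end{abstract}

\maketitle

\section{Introduction}

Two conjectures have guided much of the work on the iteration of rational functions.

\begin{conj}\label{conj:f} (Fatou). Hyperbolic maps are dense among rational functions of a given degree $d\ge 2$.
\end{conj}

\begin{conj}\label{conj:lf} (No invariant line field). Only flexible Latt\`es maps carry invariant line fields on their Julia sets.
\end{conj}

The second implies the first \cite{MSS}, \cite{MS}. Here a {\it line field} on the Julia set $J$ of $f$ is a measurable Beltrami differential $\mu$ with $|\mu|=1$ on a set $E\subset J$ of positive area and $\mu=0$ elsewhere. It is {\it invariant} if
$$f^*\mu:=(\mu\circ f)\,\frac{|f'|^2}{(f')^2}=\mu\quad\mbox{a.e.}$$
A {\it flexible Latt\`es map} is a map double covered by an integral torus endomorphism.

Conjecture \ref{conj:lf} is known for many classes of maps. Among them are quadratic polynomials which are not infinitely renormalizable (Yoccoz) or are robust \cite{mcm}, classes of real maps \cite{shen}, and maps with Cantor Julia sets \cite{YZ}. See \cite{GGP} and \cite{DLL} for recent results. These proofs find a definite non-linearity near a typical point by means of puzzles or a priori bounds.

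Another approach uses the Ruelle--Thurston operator $T$, see \cite{mak}, \cite{CM}. Levin \cite[Theorems 2.1 and 5.1]{L} considers invariant line fields supported off the grand orbit of the postcritical set. He shows that the ergodic ones are limits in measure of pullbacks of the fields $|r_\psi|/r_\psi$, where $r_\psi=(1-T)^{-1}\psi$ and $\psi$ runs over a finite list. Whether such line fields occur is left open. We show that they do not, and that no condition on the support or on the postcritical set is needed: we prove Conjecture \ref{conj:lf}.

\medskip

Let us outline the argument. Rescale the iterates near a Lebesgue point of $\mu$. Either they have a holomorphic limit, or the domain of convergence has a boundary. In the second case the line field forces the critical values to accumulate on a non-polar set (Lemma \ref{l:polar}). But $f^m$ has only $O(m)$ critical values. They cannot produce such a set at $m$ different places, so the rescaled orbit has to repeat itself (Proposition \ref{p:key}). This gives an iterate which is locally close to a translation. A second count shows that each such translation has a much finer one commuting with it. Hence typical points are recurrent in a strong sense. Finally, a third count and the planarity of the sphere confine the orbit of such a point to narrow strips, which contradicts ergodicity.

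For the quadratic family $f_c(z)=z^2+c$ the result reads as follows.

\begin{coro}\label{coro:quadr}
No $f_c$ carries an invariant line field on its Julia set. Every component of the interior of the Mandelbrot set is hyperbolic.
\end{coro}

We do not address the local connectivity of the Mandelbrot set.

Several ingredients are borrowed. Rescaling at a point of almost continuity comes from Sullivan \cite{Su}, McMullen \cite{mcm} and Shen \cite{shen}. We use Zalcman's lemma \cite{Z}, the potential-theoretic proof of Rad\'o's theorem, and Lindeberg's covering criterion for polar sets; see \cite{R} for the potential theory. Lemma \ref{l:straight} follows Fatou's principle that each petal needs its own critical value. Section \ref{s:orbit} adapts the Poincar\'e--Bendixson argument and the closest returns of circle dynamics. A different finiteness argument, based on hyperbolic metrics of punctured spheres, appears in \cite{Lim}.

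The main result, Theorem \ref{thm:main}, is reduced to two propositions in Section \ref{s:main}. Sections \ref{s:resc} and \ref{s:count} are preparatory. The propositions are proved in Sections \ref{s:rec} and \ref{s:orbit}, and Section \ref{s:app} contains the applications.

\section{Main results}\label{s:main}

\begin{theorem}\label{thm:main}
If a rational function of degree at least $2$ carries an invariant line field on its Julia set, then it is a flexible Latt\`es map.
\end{theorem}

We rely on two known facts.
\begin{itemize}
\item[(I)] If an invariant line field on $J$ is holomorphic on a non-empty open set (that is, equals $|\phi|/\phi$ there, with $\phi$ holomorphic), then $f$ is a flexible Latt\`es map \cite[Lemma 3.16]{mcm}.
\item[(II)] The invariant Beltrami differentials supported on $J$ form a space of finite dimension. Hence the support of an invariant line field is a finite union of ergodic sets \cite{MS}, \cite[Sections 3 and 5]{L}.
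\end{itemize}

{\it Until the end of Section \ref{s:orbit}, $\mu$ is an invariant line field with support $E$ which is not holomorphic on any non-empty open set.} By (I), it is enough to reach a contradiction. We replace $f$ by an iterate and conjugate it so that $\infty$ is a fixed point whose multiplier has modulus at least $2$. Let $d$ be the degree of $f$.

Fix a finite set $S\ni\infty$ with $f(S)\subset S$ and $\#S\ge3$. Let $X_n$ consist of the finite points of $S$ and the finite critical values of $f^n$. The sets $X_n$ increase, and
\begin{equation}\label{eq:X}
\#X_n\le (2d-2)n+\#S .
\end{equation}

A point $y$ is {\it good} if its orbit is infinite and free of critical points, $|\mu(y)|=1$, and
\begin{equation}\label{eq:leb}
r^{-2}\int_{B(y,r)}|\mu-\mu(y)|\to0\quad\mbox{as } r\to0 .
\end{equation}
Almost every point of $E$ is good, and images of good points are good.

\begin{definition}
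A point $y\in\C$ is strongly recurrent if for every $\theta>0$ and every sufficiently small $r>0$ there is $n\ge1$ such that $|f^n(z)-z|\le\theta r$ on $B(y,r)$.
\end{definition}

\begin{prop}\label{p:A}
Every measurable subset of $E$ of positive area contains a good point some iterate of which is strongly recurrent.
\end{prop}

\begin{prop}\label{p:B}
A good strongly recurrent point $y$ is not a density point of its limit set $\omega(y)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (II), $\omega(y)$ takes only finitely many values for $y$ in a subset of $E$ of full measure. By Lebesgue's density theorem, the points $y\in E$ which belong to $\omega(y)$ without being density points of it form a null set. The union of its preimages is also null. A good strongly recurrent point belongs to its limit set, so by Proposition \ref{p:B} it lies in this null set. This contradicts Proposition \ref{p:A}.
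\end{proof}

\section{Rescaling the line field}\label{s:resc}

Fix a bounded set $Y$ of good points on which (\ref{eq:leb}) holds uniformly. A {\it rescaling} is a sequence $(y_k,r_k)$ with $y_k\in Y$, $r_k\in\C\setminus\{0\}$ and $r_k\to0$. Put
$$h^t(z)=f^t(y_k+r_kz).$$
Times such as $t=t_k$, and the objects built from them, depend on $k$. We suppress this index. Limits and the symbols $O$, $o$ refer to $k\to\infty$. We pass to subsequences freely, and we obtain uniform statements by applying the lemmas to sequences of counterexamples. The field $(h^t)^*\mu$ does not depend on $t$, and it converges in $L^1_{loc}(\C)$ to a constant of modulus one.

The {\it valence} of a map on a set is the largest number of points of the set with the same image. The time $t$ is {\it tame} on an open set $G$ if every point of $G$ has a neighbourhood on which the valence of $h^t$ is bounded in $k$. If $t$ is tame on $G$, so is every $t'\le t$.

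\begin{lemma}\label{l:tame}
Let $t$ be tame on a domain $G$, and let $L\subset G$ be compact.
\begin{enumerate}
\item In the spherical metric, $\diam h^t(L)=o(\dist(h^t(L),\infty))$.
\item There are affine maps $M$ such that $M^{-1}\circ h^t$ converges locally uniformly on $G$ to a non-constant holomorphic function.
\item If $t'\le t$ and $\Delta\subset\C$ is a closed Jordan disc with $\partial\Delta\subset h^{t'}(L)$, then $f^{t-t'}$ has no poles in $\Delta$ for large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $h^t$ are normal on $G$. Otherwise $t\to\infty$, and by Zalcman's lemma affine reparametrizations of $h^t$ converge to a non-constant meromorphic function $u$ on $\C$. Its valence is finite by Hurwitz's theorem. A sequence is equicontinuous if its composition with $f^N$ is. Hence $u=f^N\circ u_N$ with $u_N$ meromorphic on $\C$, for every $N$, and $u$ has valence at least $d^N$. This is a contradiction. A non-constant limit of $h^t$ would be univalent on some disc and would carry a constant line field to $\mu$, which we have excluded. Thus $\diam h^t(L)\to0$.

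Rotate the sphere so that $h^t$ vanishes at a point of $G$, and divide by the maximum modulus on a small disc about this point. The resulting functions are holomorphic on any given compact set for large $k$. They are locally bounded. Indeed, their preimages of $0$ and $1$ converge to a discrete set, Montel's theorem applies off this set, and the maximum principle applies near it. In particular, $\diam h^t(L')=O(\diam h^t(L))$ for any compact sets $L,L'\subset G$ with non-empty interior.

Suppose that (1) fails. We may take such sets with $L'$ a connected neighbourhood of $L$. Then $h^t(L')$ lies in a disc about $\infty$ of radius $O(\diam h^t(L))$. Further iteration inside a linearizing neighbourhood of $\infty$ gives the image of $L$ a definite size without changing the valence on $L'$. This contradicts the first paragraph and proves (1). By (1) the rotation is asymptotically affine on $h^t(L)$, which gives (2).

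For (3), suppose that $f^j$ has no poles in $\Delta$, where $j<t-t'$. Then $f^j(\Delta)$ lies in the convex hull of $h^{t'+j}(L)$. By (1) it is spherically small, and hence so is $f^{j+1}(\Delta)$. The boundary of the latter set lies in $h^{t'+j+1}(L)$. If the set contained $\infty$, it would contain the whole exterior of the convex hull of $h^{t'+j+1}(L)$, which is not small. So $f^{j+1}$ has no poles in $\Delta$.
\end{proof}

We call a function as in (2) a {\it limit at time $t$}. An affine map is {\it real} if its derivative is real. A {\it deck germ} of a function $\phi$ is a conformal germ $\gamma$, at a non-critical point of $\phi$, with $\phi\circ\gamma=\phi$.

\begin{lemma}\label{l:real}
If $h^{t'}=h^t\circ\gamma_k$ on a disc and $\gamma_k$ converges to a non-constant $\gamma$, then $\gamma$ is real affine. In particular, all deck germs of a limit are real affine.
\end{lemma}

\begin{proof}
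The map $\gamma_k$ preserves $(h^t)^*\mu$. So $\gamma$ preserves a constant line field, that is, $(\gamma')^2>0$ wherever $\gamma'\ne0$. Hence $\gamma'$ is a real constant.
\end{proof}

If the domain $G$ of $\phi$ is convex, a deck germ $\gamma$ therefore satisfies $\phi\circ\gamma=\phi$ on all of $G\cap\gamma^{-1}(G)$.

The next lemma moves a relation between iterates back in time.

\begin{lemma}\label{l:back}
Let $t_0\le t$ and $p\ge1$, and let $h^t$ be univalent on $B(0,4R)$. Let $g$ and $\sigma$ be non-constant holomorphic maps of $B(0,2R)$ which move points by at most $R$. If $h^{t_0+p}=h^{t_0}\circ g$ and $h^{t+q}=h^t\circ\sigma$, then $h^{t_0+q}=h^{t_0}\circ\sigma$.
\end{lemma}

\begin{proof}
Both relations persist at later times. On $B(0,R)$ we have $h^t\circ g\circ\sigma=h^{t+p+q}=h^t\circ\sigma\circ g$, so $g$ and $\sigma$ commute. If $n\ge t_0$ and $h^{n+p+q}=h^{n+p}\circ\sigma$, then $h^{n+q}\circ g=h^n\circ\sigma\circ g$. By the identity theorem $h^{n+q}=h^n\circ\sigma$. Now descend to $t_0$ from a large time congruent to $t_0$ modulo $p$.
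\end{proof}

\begin{lemma}\label{l:polar}
Let $G\ni0$ be a convex domain and $a\le b$. Suppose that $a$ is tame on $G$, that $b$ is tame near $0$, and that $M^{-1}\circ h^b$ converges near $0$ to a non-constant $\phi$. If $M^{-1}(X_{b-a})$ converges to a closed polar set $Z\subset\C$, then $b$ is tame on $G$ along a subsequence.
\end{lemma}

\begin{proof}
Pass to a subsequence such that on each disc of a countable base the valence of $h^b$ either is bounded or tends to infinity. Let $U\subset G$ be the largest domain containing $0$ on which $b$ is tame. Then $M^{-1}\circ h^b\to\phi$ on $U$. By Lemma \ref{l:tame}(3) with $t'=0$, the maximum principle and Hurwitz's theorem, $U$ is simply connected.

Suppose that $U\ne G$. The set $\partial U\cap G$ has no isolated points. Let $\psi$ be a limit at time $a$ on $G$. Choose $z_*\in\partial U\cap G$ and a disc $B$ about $z_*$ such that $\psi$ is univalent near $\overline B$.

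{\bf Step 1.} {\it There are $z_j\in U$ with $z_j\to z_\infty\in\partial U\cap B$ and $\phi(z_j)\to w\in\C\setminus Z$.}

Otherwise take a non-trivial subharmonic function $e$ near the compact polar set $Z\cup\{\infty\}$ which equals $-\infty$ on this set. The function equal to $e\circ\phi$ on $U$ and to $-\infty$ off $U$ is subharmonic near $z_*$ and is not identically $-\infty$. So the complement of $U$ is polar near $z_*$. This is impossible, since the complement is connected.

{\bf Step 2.} {\it Let $D$ be a disc whose closure misses $Z$. Let $\zeta_j\in U$ tend to $z_\infty$, with $\phi(\zeta_j)$ tending to the centre of $D$. Then for large $j$ the inverse germ of $\phi$ at $\zeta_j$ extends to $\frac12D$ with values in $U$, and these extensions tend to the constant $z_\infty$.}

For large $k$ the rescaled branches of $f^{-(b-a)}$ are univalent on $D$, and they have no poles because $f(\infty)=\infty$. So $\phi'(\zeta_j)\neq0$, and the germ $\psi\circ\phi^{-1}$ extends to a univalent function $\chi_j$ on $D$ which is a limit of such branches. The time $b$ is tame at every point of $B$ which $\psi$ maps into $\chi_j(D)$. Since it is not tame at $z_\infty$, Koebe's theorem gives $\chi_j'\to0$. Hence $\chi_j(\frac12D)\subset\psi(B)$ for large $j$, and $\psi^{-1}\circ\chi_j$ is the required extension.

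{\bf Step 3.} By Steps 1 and 2 there are inverse branches $g_j$ of $\phi$ near $w$ which tend to $z_\infty$. By Lemma \ref{l:real}, $g_j=A_j\circ g_1$, where the $A_j$ are real affine and tend to the constant $z_\infty$. Let $W$ be the union of all domains which contain $g_1(w)$ and are mapped into $U$ by $A_j$ for all large $j$. Like $U$, it is simply connected. On each of these domains $\phi\circ A_j$ is independent of $j$ for large $j$, since it equals $\phi$ near $g_1(w)$. This defines a holomorphic function $\pi$ on $W$ whose deck germs are real affine.

Put $W_0=W\setminus\pi^{-1}(Z)$. Step 2, applied to $\zeta_j=A_j(\zeta)$ for $\zeta\in W_0$, shows that $\pi:W_0\to\C\setminus Z$ is a covering. Both sets are connected, because $Z$ is polar. So each deck germ continues along all paths in $W_0$, and as an affine map it preserves $W_0$ and $\pi$. It also preserves $W$, because every point of $W$ is encircled by a Jordan curve in $W_0$. These affine maps form a solvable group $\Gamma$ acting discontinuously on $W$, and $\pi$ identifies $W/\Gamma$ with a domain containing $\C\setminus Z$.

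If $W\neq\C$, then $\Gamma$ is conjugate to an elementary Fuchsian group, and $W/\Gamma$ is a disc, a punctured disc or an annulus. Each of these carries a non-constant bounded holomorphic function, whereas $\C\setminus Z$ does not. So $W=\C$. For a fixed large $j$, the entire function $\pi\circ A_j^{-1}$ then agrees with $\phi$ on $U$. Hence $\phi'$ is bounded near $z_\infty$, which contradicts $g_j'\to0$.
\end{proof}

\section{Counting critical values}\label{s:count}

A family of discs, counted with multiplicity, is {\it $n$-sparse} if for every $\rho>0$ each disc of radius $\rho$ contains the centres of at most $n$ members with radius in $[\rho,2\rho]$. For $Z\subset\C$, let $N_{R,j}(Z)$ be the largest number of points of $Z\cap B(0,R)$ with mutual distances greater than $2^{-j}$.

\begin{lemma}\label{l:count}
Let $X\subset\C$ be finite, and let $\cB$ be a finite $n$-sparse family of discs $B=B(p_B,\rho_B)$.
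\begin{enumerate}
\item For $j\ge1$,
$$\sum_{B\in\cB}N_{R,j}\big((X-p_B)/\rho_B\big)\le C_R\,(\#\cB+nj\,\#X).$$
\item Suppose that for each $B$ there is $D_B\ge1$ such that $B(p_B,\Lambda D_B\rho_B)$ contains two points of $X$ at distance at least $D_B\rho_B/\Lambda$. Then $\sum_B D_B^{-3}\le C_\Lambda n\,\#X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $X=\{w_1,w_2,\dots\}$ so that each $w_i$ is as far as possible from the preceding points. Let $d_i$ be this distance, with $d_1=\infty$. For every $\eps>0$ the points with $d_i>\eps$ are $\eps$-separated, and each point of $X$ is within $\eps$ of one of them.

(1) The term for $B$ is at most the number of $w_i\in B(p_B,(R+1)\rho_B)$ with $d_i>2^{-j-1}\rho_B$. At most $C_R$ of them have $d_i>\rho_B$. Apart from these, a given $w_i$ is counted only by discs with $d_i\le\rho_B<2^{j+1}d_i$, hence at most $C_Rnj$ times.

(2) Taking $\eps=D_B\rho_B/(3\Lambda)$, we find $i$ such that $d_i$ is comparable to $D_B\rho_B$ and $|w_i-p_B|\le2\Lambda D_B\rho_B$. A given $i$ serves at most $C_\Lambda n4^j$ discs with $2^j\le D_B<2^{j+1}$. Sum over $j$ and $i$.
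\end{proof}

The following lemma verifies the hypothesis of part (2).

\begin{lemma}\label{l:obst}
There is $\Lambda=\Lambda(f)$ with the following property. Let $p\ge1$, and let $G$ be a branch of $f^{-p}$ which is holomorphic on $B(w,D)$ and on no larger concentric disc. If $|G(w)-w|\le D/10$ and $|G'(w)-1|\le1/10$, then $B(w,\Lambda D)$ contains two points of $X_{2p}$ at distance at least $D/\Lambda$.
\end{lemma}

\begin{proof}
Take counterexamples with $\Lambda\to\infty$. There is a critical value $v$ of $f^p$ with $|v-w|=D$. Use the affine coordinate in which $v=0$ and $w=1$. The annulus $\cA=\{1/\Lambda<|z|<\Lambda/2\}$ misses $X_{2p}$. The component of $f^{-p}(\cA)$ containing $G(1)$ is an annulus covering $\cA$ with some degree $m$. It omits $0$, since $f^p(v)\in X_{2p}\cup\{\infty\}$.

The function $G(e^\zeta)$ continues to the strip $|\re\zeta|<\log(\Lambda/2)$ and is injective modulo $2\pi im$. By Koebe's theorem it converges to a non-constant entire function without zeros. This function cannot be injective, so $m$ is bounded. The limit is then $\lambda e^{\pm\zeta/m}$. The hypotheses give $m=1$, the plus sign, and $|\lambda-1|\le1/10$. So $G$ is single-valued on $\cA$ and close to $\lambda z$ on the circle $\beta=\{|z|=3\}$.

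On both sides of $\beta$ there are annuli of large modulus which miss $S$. So $\beta$ bounds a spherically small disc $\Delta$, namely the one containing at most one point of $S$. Pull $\Delta$ back along $G$, one step at a time. The preimages of a small disc are small discs. The one we follow is mapped with degree one on its boundary, hence univalently. It is again surrounded by an annulus of the same large modulus which misses $S$, so it satisfies the same bound on its size. Thus $G$ extends univalently to $\Delta$.

If $\Delta=\{|z|<3\}$, this contradicts the maximality of $D$. Otherwise $G$ fixes $\infty$, and the multiplier of $f^p$ at $\infty$ is close to $\lambda$. This contradicts our normalization.
\end{proof}

A rescaling has a {\it repetition} if there are times $t<t'$, tame near $0$, and affine maps $M$ such that $M^{-1}\circ h^t$ and $M^{-1}\circ h^{t'}$ have the same non-constant limit near $0$.

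Let $T$ be tame near a closed disc $G_0$ centred at $0$. Suppose that there is no repetition among the times of an interval ending at $T$. Then, for $t$ in this interval,
\begin{equation}\label{eq:sparse}
\mbox{the discs } B\big(h^t(0),\diam h^t(G_0)\big)\mbox{ are $n$-sparse with } n=O(1).
\end{equation}
Indeed, otherwise an unbounded number of the maps $h^t$ are bounded on $G_0$ in a common affine coordinate in which $\diam h^t(G_0)\ge1$. By Montel's theorem two of them have the same limit, and it is non-constant by Lemma \ref{l:tame}(2).

\begin{prop}\label{p:key}
Let $G\ni0$ be a convex domain, $m\ge1$ and $0\le b-a=O(m)$. Suppose that $a$ is tame on $G$, that $b+m$ is tame near $0$, and that there is no repetition among the times in $[b,b+m]$. Then $b$ is tame on $G$ along a subsequence.
\end{prop}

\begin{proof}
For $t\in[b,b+m]$, let $Z_t$ be the set $X_{b+m-a}\cup\{\infty\}$ in the affine coordinate in which the disc (\ref{eq:sparse}) is $\D$. Choose $t$ uniformly at random. The laws of $Z_t$ converge to the law of a random compact subset $Z$ of the sphere. The function $N_{R,j}$ is lower semicontinuous in the Hausdorff topology. By (\ref{eq:X}), (\ref{eq:sparse}) and Lemma \ref{l:count}(1), the expectation of $N_{R,j}(Z)$ is at most $C'_Rj$. By Fatou's lemma, almost surely
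$$\liminf_{j\to\infty} N_{R,j}(Z)/j<\infty\quad\mbox{for every integer } R\geq 1.$$

Such a set $Z$ is polar. Indeed, let $\nu$ be a probability measure on a compact subset of $Z\cap B(0,R)$. By the Cauchy--Schwarz inequality, $\nu\times\nu$ gives mass at least $1/N_{R,j}(Z)$ to the pairs at distance at most $2^{1-j}$. As $N_{R,j}$ increases with $j$, the series $\sum_j1/N_{R,j}(Z)$ diverges. So $\nu$ has infinite logarithmic energy.

Choose a polar $Z$ in the support of the limit law, and times $t\in[b,b+m]$ with $Z_t\to Z$. By Lemma \ref{l:polar}, $t$ is tame on $G$, and hence so is $b$.
\end{proof}

\section{Strong recurrence. Proof of Proposition \ref{p:A}}\label{s:rec}

\subsection{Repetitions exist}

\begin{lemma}\label{l:rep}
For every $x\in Y$, some rescaling with $y_k=x$ has a repetition.
\end{lemma}

\begin{proof}
Assume that none has. For $t\ge2$, let $s(t)$ be the largest $s$ such that $f^t$ has valence at most $2$ on $B(x,s)$. This function is positive and non-increasing, and it tends to $0$ because $x\in J$. There is $C_0$ such that $s(t+1)\ge s(t)/C_0$. Indeed, at the scale $s(t)$ the time $t+1$ is tame on $\D$. If $s(t+1)/s(t)\to0$, its limit has local degree at least $3$ at $0$, hence a deck germ which is not real.

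{\bf Step 1.} Call $t$ {\it $r$-regular} if $f^t$ has valence at most $2$ on each disc of radius $s(t)/20$ centred in $B(x,r)$. Every $t$ is $s(t)/2$-regular. We claim that, for every $C$ and all large $t$,
\begin{equation}\label{eq:reg}
t \mbox{ is $r$-regular and } r\le Cs(t+2m)\ \Longrightarrow\ t+m\mbox{ is $r/2$-regular}.
\end{equation}

Take counterexamples with $t\to\infty$ and rescale by $r$. We may assume that $m\ge1$ and $s(t+m)/r\to s\in(0,1]$. By Proposition \ref{p:key}, $t+m$ is tame on $\D$. Its limit $\phi$ has valence at most $2$ on $B(0,s)$. On the other hand, some disc of radius $s/19$ in $B(0,3/5)$ contains three non-critical points of one fibre of $\phi$. Two of them, $z_1$ and $\gamma(z_1)$, are related by a deck germ with $\gamma'>0$. As $\phi$ is not constant, $\gamma$ has no fixed point in $\D$. Hence $|\gamma'-1|$ and $|\gamma(0)|$ are at most $\frac52|\gamma(z_1)-z_1|<s/3$. Then $0$, $\gamma(0)$, $\gamma^2(0)$ are three points of one fibre in $B(0,s)$, a contradiction.

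{\bf Step 2.} Call $t$ {\it $\Lambda$-deep} if it is $\Lambda s(t)$-regular. Let $M_t(w)=f^t(x)+\rho_tw$, with $\rho_t>0$ chosen so that
$$\psi_t(z)=M_t^{-1}f^t(x+s(t)z)$$
has maximum modulus $1$ on $|z|\le1/2$.

If $t$ is $\Lambda$-deep and $t,\Lambda\to\infty$, then $\psi_t$ converges to an entire function $\phi$. The deck germs of $\phi$ form a discontinuous group of real affine maps of $\C$. Their derivatives are therefore $\pm1$, and by Liouville's theorem the translations among them form a cyclic group. The function $\phi$ is injective on the quotient. So, up to affine changes in the source and in the target, $\phi$ is $z$, $z^2$, $e^z$ or $\cos z$. The definition of $s(t)$ excludes the first two cases, and shows that the primitive period of $\phi$ has modulus in $[1,2]$.

The {\it core} of $\phi$ is its omitted value in the exponential case, and the segment between its critical values in the cosine case. By the normalization, all cores lie in a fixed disc $B(0,R_0)$.

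Let $t\le t'$ be two such sequences, with $s(t)/s(t')\to\lambda<\infty$. The {\it transition} $M_{t'}^{-1}\circ f^{t'-t}\circ M_t$ has no poles in any given disc, by Lemma \ref{l:tame}(3), and it is bounded on each large circle. So it converges to an entire function $F$ with
$$F(\phi(z))=\tilde\phi(\lambda z),\qquad \tilde\phi=\lim\psi_{t'}.$$
If $\phi$ is an exponential, then $\tilde\phi$ is bounded on a half-plane. If $\phi$ is a cosine, then $\tilde\phi$ has critical points. So both are of the same type, and up to affine changes $F$ is a power or a Chebyshev polynomial. We conclude:
\begin{itemize}
\item[($*$)] $\lambda/2\le\deg F\le2\lambda$, the critical points of $F$ lie in the core of $\phi$, and its critical values lie in the core of $\tilde\phi$.
\end{itemize}

{\bf Step 3.} Put $D_t=M_t(B(0,R_0+1))$. A {\it $\Lambda$-cycle} is a pair $(t,p)$ with $p\ge1$ such that $t$ is $\Lambda$-deep and $D_t$ contains both $c$ and $f^p(c)$ for some critical point $c$ of $f$. For given $p$ there are only finitely many. Indeed, the discs $D_t$ become small, and the orbit of $x$ cannot approach a periodic critical point.

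Let $\lambda_0=3d^{2d-2}$. We claim that, if $\Lambda$ and $t_1$ are large:
\begin{itemize}
\item[($**$)] if all times in $[t_1,t_2]$ are $\Lambda$-deep and $s(t_2)\le s(t_1)/\lambda_0$, then there is a $\Lambda$-cycle $(t,p)$ with $t_1<t\le t_2$ and $p\le t_2-t_1$.
\end{itemize}

Take counterexamples with $\Lambda,t_1\to\infty$. We may decrease $t_2$ so that $s(t_1)/s(t_2)\le C_0\lambda_0$. Call $t\in[t_1,t_2)$ a hit if $D_t$ contains a critical point of $f$. By ($*$) applied to the step from $t$ to $t+1$, any critical point which stays bounded in the coordinate $M_t^{-1}$ lies in $D_t$. So by the chain rule the transition over an interval without hits has an affine limit. The total degree exceeds $d^{2d-2}$, and one step has degree at most $d$. Hence there are more than $2d-2$ hits, and two of them, $t'<t$, involve the same critical point $c$. The point $f^{t-t'}(c)$ is a critical value of the transition from $t'$ to $t$. By ($*$) it lies in $D_t$, so $(t,t-t')$ is a $\Lambda$-cycle. This proves ($**$).

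{\bf Step 4.} Fix a large $\Lambda$, and then a time $T$ which is large in terms of $\Lambda$. Let $\Delta(t)$ be the least $m$ with $s(t+m)\le s(t)/\Lambda^2$. Suppose that $t_0\ge T$ and that $m=\Delta(t_0)\le\Delta(t)$ for all $t\ge t_0$. Then $s(t_0+2m)\ge s(t_0)/(C_0\Lambda^2)^2$. By (\ref{eq:reg}), all times in $[t_0,t_0+m]$ are $s(t_0)/4$-regular. They are $\Lambda$-deep once $s$ has dropped to $s(t_0)/(4\Lambda)$. By ($**$) there is a $\Lambda$-cycle $(t,p)$ with $t\ge T$ and $p\le m$.

Among the $\Lambda$-cycles with $t\ge T$, choose one with the least $p$, and then with the largest $t$. The preceding paragraph, applied to a minimum point of $\Delta$ on $[T,\infty)$, gives $\Delta\ge p$ on $[T,\infty)$. By (\ref{eq:reg}), all times in $[t,t+5p]$ are $\Lambda s(t)/2$-regular. So they are $\Lambda/2$-deep, and they are $\Lambda$-deep once $s$ has dropped to $s(t)/2$. From then on $s$ cannot drop by the factor $\lambda_0$ within time $p$, by ($**$) and the choice of the cycle. Hence $s(t)/s(t+5p)$ is bounded independently of $\Lambda$.

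Now let $\Lambda\to\infty$. The transition from $t$ to $t+p$ has a critical point at $c$. So its limit has degree at least $2$, and $f^p(c)\in D_{t+p}$ by ($*$). The ratio $\rho_{t+p}/\rho_t$ does not tend to $0$. Otherwise $f^p$ would map $M_t(B(0,R_0+2))$ into itself, whereas this disc contains $f^t(x)\in J$. Since $|c-f^p(c)|=O(\rho_t)$, the point $c$ stays bounded in the coordinate $M_{t+p}^{-1}$. As in Step 3, $c\in D_{t+p}$.

Repeating this twice, we get $c,f^p(c)\in D_{t+3p}$, and the transition from $t$ to $t+3p$ has degree at least $8$. By ($*$), $s(t+3p)\le s(t)/2$. So $(t+3p,p)$ is a $\Lambda$-cycle, contrary to the choice of $t$.
\end{proof}

\subsection{Every translation has a finer one}

Fix a large absolute constant $H$ and a much larger constant $K$. A {\it shift} at $y\in Y$ consists of integers $t_0\ge0$, $p\ge1$ and a complex number $\eps\ne0$ such that, with $h^t(z)=f^t(y+\eps z)$, the map $h^{t_0}$ is univalent on $B(0,K)$ and
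$$h^{t_0+p}=h^{t_0}\circ g,\qquad g(0)=1,\qquad |g'-1|\le K^{-2}\quad\mbox{on } B(0,K/2).$$

\begin{lemma}\label{l:finer}
For every $\theta>0$ there is $\eps_0>0$ such that each shift with $|\eps|<\eps_0$ admits $q\ge1$ and a holomorphic $\sigma$ with
$$h^{t_0+q}=h^{t_0}\circ\sigma,\qquad|\sigma(z)-z|\le\theta\quad\mbox{on } B(0,4).$$
\end{lemma}

\begin{proof}
Take counterexamples with $\eps\to0$. They form a rescaling. It has no repetition among the times $t\ge t_0$ for which $h^t$ is univalent on $B(0,H/3)$. Indeed, such a repetition gives $h^{t+q}=h^t\circ\sigma$ with $\sigma\to\mathrm{id}$ on $B(0,H/4)$, and Lemma \ref{l:back} moves this relation to the time $t_0$.

{\bf Step 1.} For $|u|,|v|\le3H$ define $\chi(u+iv)$ by
$$\chi(u+iv)=(1-u)iv+u\,g(iv)\quad(0\le u\le1),\qquad\chi(\zeta+1)=g(\chi(\zeta)).$$
This homeomorphism and its derivative are close to the identity. Put
$$Q(\eta)=\chi(\{|u|<2H,\ |v|<\eta\}).$$
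Let $\eta(t)$ be the largest $\eta\le H$ such that $h^t$ is univalent on $Q(\eta)$, or $0$ if there is none. This function is non-increasing. It equals $H$ for $t\le t_0+10p$, and it tends to $0$ as $t\to\infty$ because $y\in J$. Let $T$ be the last time with $\eta(T)\ge H/2$.

For $t_0\le t\le T$ put $\psi_t=(h^t-h^t(0))/(h^t)'(0)$. The germ $G_t=\psi_t\circ g^{-1}\circ\psi_t^{-1}$ at $0$ is a rescaled branch of $f^{-p}$. Let $D_t$ be the radius of the largest disc about $0$ to which it extends holomorphically. We claim that there are constants $C,D_0$ with
\begin{equation}\label{eq:pen}
\eta(t)-\eta(t+p)\le CD_t^{-10}\quad\mbox{whenever } D_t\ge D_0 .
\end{equation}

Drop the index $t$ from $\psi,G,D$, and put $a=1/320$. Since $H$ is large, Koebe's theorem gives $|G(0)|\le2$, $|G'(0)-1|\le a/2$ and $D\ge H/16$. It also gives $|G'-1|\le a$ on $B(0,c_0D)$, for an absolute $c_0>0$. So $|G(w)-w|\le2+a|w|$ there.

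Fix $u\in[0,1]$ and let $z=\chi(u+iv)$, with $|v|$ growing from $0$. As long as $\psi(z)$ stays in $B(0,c_0D)$, we have $\psi(g^{-1}z)=G(\psi(z))$. Put $\rho=\frac14\min(1,\eta(t)-|v|)$. On $B(z,\rho)$ the function $\psi$ is univalent and omits $\psi(g^{-1}z)$. It has no pole there, since a pole at $z'$ would give a second pole at $g(z')$. By the one-quarter theorem,
$$\rho\,|\psi'(z)|\le4\,(2+a|\psi(z)|).$$
Integration gives $|\psi(z)|\le C_H\delta^{-1/10}$ for $|v|\le\eta(t)-\delta$, where $0<\delta<1$. Applying $G^{\pm1}$ at most $2H$ times, we get the same bound on all of $Q(\eta(t)-\delta)$, with a larger $C_H$. This reasoning is valid provided that $C_H\delta^{-1/10}\le c_0D/2$. The rescaled map $f^p$ equals $G^{-1}$ on $B(0,c_0D/2)$ and is injective there. So $h^{t+p}$ is univalent on $Q(\eta(t)-\delta)$, which proves (\ref{eq:pen}).

{\bf Step 2.} By (\ref{eq:sparse}) and Koebe's theorem, the discs $B(h^t(0),|(h^t)'(0)|)$ with $t_0\le t\le T$ are $O(1)$-sparse. Lemmas \ref{l:obst} and \ref{l:count}(2), with $X=X_{2p}$, give $\sum_tD_t^{-3}=O(p)$. So for some residue class modulo $p$,
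$$\sum D_t^{-3}=O(1),\qquad\sum\big(\eta(t)-\eta(t+p)\big)\ge H/2,$$
where both sums run over the times $t\in[t_0,T]$ in this class. Fix $D_1$ large. By (\ref{eq:pen}), the times with $D_t\ge D_1$ contribute less than $H/4$ to the second sum. Only boundedly many times remain. Hence there are $\kappa>0$, independent of $k$, and $t\le T$ such that
\begin{equation}\label{eq:drop}
\eta(t)\ge H/2,\qquad\eta(t+p)\le\eta(t)-\kappa .
\end{equation}

{\bf Step 3.} Pass to the limit, keeping the names $g$ and $\chi$, and let $\eta=\lim\eta(t)$. By Lemma \ref{l:real}, $g$ is real affine. So $\chi$ maps horizontal segments into $g$-invariant straight lines, and the sets
$$Q_j=\chi(\{|u|<2H+j,\ |v|<\eta\})$$
are convex trapezoids.

The time $t$ is tame on $Q_0$. Since $h^t=h^{t-5p}\circ g^5$, it is also tame on $g^{-5}(Q_0)$. The map $h^{t+6p}=h^t\circ g^6$ is univalent on $B(0,H/3)$. Proposition \ref{p:key}, with $a=t$, $b=t+5p$ and $m=p$, shows that $t+5p$ is tame on $Q_0$. Hence $t$ is tame on $g^5(Q_0)$, and so on $Q_5$.

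Let $\psi=\lim\psi_t$ on $Q_5$. It is univalent on $B(0,H/3)$. The rescaled maps $f^p$ converge on $\psi(Q_4)$ to a function $F$ with $F\circ\psi=\psi\circ g$. If $F$ were injective on $\psi(Q_1)$, then $h^{t+p}$ would be univalent on $Q(\eta-\kappa/2)$ for large $k$, contrary to (\ref{eq:drop}). So there are points $z_1,z_2\in g(Q_1)$ with
\begin{equation}\label{eq:pair}
\psi(z_1)=\psi(z_2),\qquad\psi(g^{-1}z_1)\ne\psi(g^{-1}z_2).
\end{equation}
Moving them slightly, we may assume that $z_i$ and $g(z_i)$ are not critical for $\psi$.

Let $\gamma$ be the deck germ taking $z_1$ to $z_2$. By symmetry we may assume that $|\gamma'|\le1$. Applying $F$, we see that $\gamma_1=g\gamma g^{-1}$ is a deck germ taking $g(z_1)$ to $g(z_2)$. By (\ref{eq:pair}) and convexity, $\gamma_1\ne\gamma$. Put $u_i=g(z_i)-z_i$. Then $\gamma_1-\gamma$ is the constant $\omega=u_2-\gamma'u_1$, and $0<|\omega|\le3$.

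Consider the two points
$$\gamma(gz_1)=z_2+\gamma'u_1,\qquad\gamma_1(z_1)=g(z_2)-\gamma'u_1 .$$
They are close to the $g$-invariant line through $z_2$, and their midpoint is on it. So one of them lies in $Q_5$. Near $g(z_1)$ in the first case, and near $z_1$ in the second, we have $\psi\circ\gamma=\psi=\psi\circ\gamma_1$. Thus translation by $\omega$ is a deck germ of $\psi$. By convexity $\psi(\omega)=\psi(0)$, which contradicts univalence on $B(0,H/3)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:A}}

By Egorov's theorem we may take $Y$ of positive area inside the given set. Let $x\in Y$ be a density point of $Y$. Lemma \ref{l:rep} gives a repetition at times $t<t'$. Choose a non-critical point $z_0$ of the common limit, and points $y=x+r_k(z_0+o(1))$ in $Y$. Near $z_0$ we have $h^{t'}=h^t\circ\tau$ with $\tau\to\mathrm{id}$. The map $\tau$ does not fix the point corresponding to $y$, because $y$ has an infinite orbit. So there are shifts with arbitrarily small $|\eps|$ at points of $Y$.

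Fix one with $|\eps|$ small enough for Lemma \ref{l:finer} to apply with $\theta=K^{-2}$. By Cauchy's estimate, the map given by the lemma is again a shift at $y$, with the same $t_0$. Return to the original coordinate. By induction we get maps $\sigma_n$ with $f^{t_0+q_n}=f^{t_0}\circ\sigma_n$, and numbers $\eps_n=\sigma_n(y)-y\to0$, such that
$$|\sigma_{n+1}(z)-z|\le\theta_n|\eps_n|\ \mbox{ on } B(y,4|\eps_n|),\qquad\theta_n\to0 .$$

Let $\theta>0$ and $|\eps_{n+1}|\le r\le|\eps_n|$, with $n$ large. On $B(y,r)$ the map $\sigma_{n+1}$ moves points by at most $|\eps_{n+1}|+\theta_nr$. This is at most $\theta r$ if $r\ge2|\eps_{n+1}|/\theta$. Otherwise a bounded power of $\sigma_{n+1}$ is a shift of size between $r/2$ and $3r$. Lemma \ref{l:finer} then gives a map of the same kind which moves the points of $B(y,r)$ by at most $\theta r$. Since $f^{t_0}$ is conformal near $y$, the point $f^{t_0}(y)$ is strongly recurrent. \qed

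\section{Orbits of strongly recurrent points. Proof of Proposition \ref{p:B}}\label{s:orbit}

Translate the given point to $0$ and take $Y=\{0\}$. Consider the times $t\ge1$ with $|(f^t)'(0)-1|<1/2$. Let $q_1$ be the first of them, and let $q_{k+1}$ be the first of them with $|f^t(0)|<|f^{q_k}(0)|$. Put $v_k=f^{q_k}(0)$.

By strong recurrence $v_k\to0$, and there are $R_k\to\infty$ and times $c_k$ such that $|f^{c_k}(z)-z|\le|v_k|/R_k$ on $B(0,2R_k|v_k|)$. For large $k$ we have $c_k\ge q_{k+1}$, and
\begin{equation}\label{eq:univ}
f^t\mbox{ is univalent and has no poles on } B(0,R_k|v_k|),\quad t\le c_k .
\end{equation}
By Koebe's theorem, these maps are asymptotically affine at the scale $|v_k|$. We write
$$r=|v_k|,\qquad v=v_{k+1},\qquad b=q_{k+1},\qquad g=f^b,\qquad V(z)=g(z)-z .$$
A {\it near-translation} is a sequence of maps $\alpha$ such that $\alpha(rz)/r$ converges locally uniformly on $\C$ to a translation.

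\subsection{Closest returns}

\begin{lemma}\label{l:sep}
The map $f^{q_k}$ is a near-translation. If $0\le i\le i'\le b$ and $f^i(z)=f^{i'}(z')$ with $z,z'=O(r)$, then $f^{i'-i}$ is a near-translation by $z-z'+o(r)$. If moreover $0<i'-i<b$, then $|z-z'|\ge(1-o(1))r$.
\end{lemma}

\begin{proof}
Put $\alpha=f^{q_k}$. At the scale $r$ it converges to an affine map, whose derivative $\lambda$ is positive by Lemma \ref{l:real}. If $\lambda\ne1$, then $\alpha$ has a unique fixed point $z_*=O(r)$. The commuting map $f^{c_k}$ also fixes $z_*$, and
$$\alpha'(z_*)^{c_k}=\big((f^{c_k})'(z_*)\big)^{q_k}.$$
Since $q_k\le c_k$ and $(f^{c_k})'(z_*)\to1$, we get $\lambda=1$ after all.

If $f^i(z)=f^{i'}(z')$, then $f^i(\alpha z)=f^{i'}(\alpha z')$. So the derivatives of $f^i$ and $f^{i'}$ are asymptotically equal, and $(f^i)^{-1}\circ f^{i'}$ is a near-translation. By Lemma \ref{l:back} it equals $f^{i'-i}$. The last claim follows from the definition of $q_{k+1}$.
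\end{proof}

In particular $g$ is a near-translation. The next lemma is stronger, because $|v|$ may be much smaller than $r$.

\begin{lemma}\label{l:straight}
$V(rz)/v\to1$ locally uniformly on $\C$.
\end{lemma}

\begin{proof}
We have $V'(rz)\to0$ locally uniformly. Put $m(s)=\max_{|z|\le s}|V(z)|$. It is enough to prove the following.

{\it Claim. If $|v|\le s\le r$ and $m(2s)\le3m(s)$, then $V(sz)/m(s)$ converges on $\C$ to a non-zero affine function.}

Indeed, for large $k$ the Claim passes the inequality $m(2s)\le3m(s)$ from $s$ to $2s$, and the inequality holds for $s=|v|$. So $V(rz)/m(r)$ has a non-zero affine limit. As $\alpha=f^{q_k}$ commutes with $g$, we have $V(\alpha z)=(1+o(1))V(z)$. Hence the limit is periodic, and so constant.

The Claim is clear if $s=O(|v|)$. Otherwise $M:=s/m(s)\to\infty$. Pass to a subsequence such that on each disc of a countable base the supremum of $|V(sz)|/m(s)$ either is bounded or tends to infinity. Let $U\supset B(0,2)$ be the largest domain of local boundedness. It is simply connected, and on it $V(sz)/m(s)$ tends to a function $\cV\not\equiv0$. For small $\tau>0$, the rescaled iterates $g^{[\tau M]}$ converge locally to the time-$\tau$ flow of $\cV$. By Lemma \ref{l:real}, $\cV$ is affine. Suppose that $U\ne\C$. We will find too many critical values.

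{\bf Step 1.} Take a point of $\partial U$ where $\cV\neq0$. Choose a neighbourhood of it, of diameter less than $1/2$, on which $\xi=\int dz/\cV$ is a coordinate. The boundary points which are touched by $\xi$-discs contained in $U$ are dense in this part of $\partial U$, so there are infinitely many. Given $n$, choose distinct such points $\xi_1,\dots,\xi_n$ and discs $\Delta_j$ with $\xi_j\in\partial\Delta_j$ and $\overline{\Delta_j}\setminus\{\xi_j\}\subset U$. We may arrange that the inner unit normals $\nu_j$ at $\xi_j$ differ from each other by less than $1/100$.

Let $\cF$ be the open set of $w\in\C$ such that $V(w)\ne0$ and $|g'-1|<K^{-2}$ on the closed disc $\overline B(w,K|V(w)|)$. A solution of the complex differential equation $\Phi'=V\circ\Phi$ which starts in $\overline\cF$ at a point where $V\neq0$ exists for complex times up to $K/2$, and $V$ is almost constant along it. Let $\Phi_j$ be the solution such that $\Phi_j(M\xi)/s$ is the point with coordinate $\xi$ when $\xi$ is the centre of $\Delta_j$. Then $\Phi_j(M\xi)/s$ converges on $\Delta_j$ to the inverse of the coordinate map. Let $\Omega_j$ be the largest disc concentric with $M\Delta_j$ on which $\Phi_j$ is holomorphic with values in $\cF$.

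If $\Phi_j(\zeta)=\Phi_j(\zeta+\omega)$ for two points of $\Omega_j$, then $\omega$ is a period of $\Phi_j$, by uniqueness of solutions. Small periods would be visible at the centre. Hence there is $\delta_j>0$ such that
\begin{equation}\label{eq:per}
\Phi_j\mbox{ is injective on subsets of }\Omega_j\mbox{ of diameter at most }\delta_jM .
\end{equation}
By Koebe's theorem the maps $\Phi_j(M\xi)/s$ are normal on the limit of the discs $\Omega_j/M$. This limit cannot be larger than $\Delta_j$, since otherwise $V(sz)/m(s)$ would converge near $\xi_j$. So $\Omega_j/M\to\Delta_j$. There is a point $\zeta_j\in\partial\Omega_j$ with $w_j:=\Phi_j(\zeta_j)\in\partial\cF$ and $V(w_j)\neq0$, and $\zeta_j/M\to\xi_j$. The maximum of $|g'-1|$ on $\overline B(w_j,K|V(w_j)|)$ equals $K^{-2}$.

{\bf Step 2.} For $0\le i<b$ put $w_{ij}=f^i(w_j)$ and $\Psi_{ij}=f^i\circ\Phi_j$. The map $f^i$ is univalent wherever $g$ is, and it commutes with $g$. By Koebe's theorem,
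\begin{equation}\label{eq:ode}
\Psi_{ij}'=(1+O(1/K))\,V\circ\Psi_{ij}
\end{equation}
within distance $2$ of $\Omega_j$, with an absolute implied constant.

We claim that $|w_{ij}-w_{i'j'}|\ge|V(w_{i'j'})|/2$ whenever $(i,j)\ne(i',j')$. Otherwise $w_{ij}=\Psi_{i'j'}(\zeta')$ with $|\zeta'-\zeta_{j'}|<1$. Lift the path $\tau\mapsto\Psi_{ij}(\zeta_j+\tau\nu_j)$ by $\Psi_{i'j'}$, starting at $\zeta'$. By (\ref{eq:ode}) the velocity of the lift is within $1/50$ of $\nu_{j'}$. So the lift enters $\Omega_{j'}$ and exists up to $\tau=\delta M$, for a small fixed $\delta>0$. At this time we obtain $f^i(z)=f^{i'}(z')$, where $z/s$ and $z'/s$ are close to the points with coordinates $\xi_j$ and $\xi_{j'}$. In particular $|z-z'|<r/2$. Lemma \ref{l:sep} gives $i=i'$, so $z=z'$ by (\ref{eq:univ}). For small $\delta$ this forces $j=j'$.

Thus the $nb$ discs $B(w_{ij},|V(w_{ij})|)$ are sparse, with an absolute constant.

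{\bf Step 3.} Let $D_{ij}|V(w_{ij})|$ be the radius of the largest disc about $w_{ij}$ to which the branch $f^i\circ g^{-1}\circ(f^i)^{-1}$ of $f^{-b}$ extends. This branch satisfies the hypotheses of Lemma \ref{l:obst}. We claim that $D_{ij}\le D_0$ for large $k$, where $D_0$ depends only on $K$.

Suppose that $D_{ij}$ is very large. By Koebe's theorem $g$ is univalent and almost affine on a very large disc about $w_{ij}$, in the unit $|V(w_{ij})|$. The same is then true of $f^{b-i}$. This map commutes with $g$ and takes $w_{ij}$ to $g(w_j)$. So $g$ is almost affine on a very large disc about $w_j$, in the unit $|V(w_j)|$. There $V$ is close to an affine function whose derivative has modulus $K^{-2}$. Hence, near $\zeta_j$, the solution $\Phi_j$ is close to an exponential with period of modulus $2\pi K^2$. It is therefore not injective on a subset of $\Omega_j$ of bounded diameter, contrary to (\ref{eq:per}).

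Lemmas \ref{l:obst} and \ref{l:count}(2) now give $nb\,D_0^{-3}\le C\,\#X_{2b}$, with $C$ independent of $n$. For large $n$ this contradicts (\ref{eq:X}).
\end{proof}

\subsection{Planarity}

Put $N=r/|v|\ge1$. By Lemma \ref{l:straight}, $\zeta(z)=\int_0^zdw/V(w)$ is a coordinate on the region $z=O(r)$, with $\zeta(z)=z/v+o(N)$. By Cauchy's estimate $V'=o(1/N)$ there. So in this coordinate
$$g(\zeta)=\zeta+1+o(1/N).$$
A near-translation $\alpha$ commuting with $g$ satisfies $V(\alpha z)=(1+o(1/N))\alpha'(z)V(z)$. So in the coordinate $\zeta$,
\begin{equation}\label{eq:flat}
\frac{d\alpha}{d\zeta}=1+o(1/N),\qquad\alpha(\zeta)=\zeta+A+o(1),
\end{equation}
where $A=O(N)$ is a constant.

\begin{lemma}\label{l:plane}
If $0<a<b$ and $\alpha=f^a$ is a near-translation, then $\im A\to0$.
\end{lemma}

\begin{proof}
Suppose that $|\im A|\ge\delta>0$. Put $x_t=f^t(0)$ and $c=c_{k+1}$, so that $x_c=o(|v|)$. First, $c\ge Nb/2$. Otherwise $c=jb+i$ with $j\le N/2$ and $0\le i<b$, and $f^i(g^j(0))=x_c$. By Lemma \ref{l:straight}, $g^j(0)=(1+o(1))jv$. For $i>0$ this contradicts Lemma \ref{l:sep}, and for $i=0$ it contradicts $x_c=o(|v|)$.

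For $z=O(r)$ and $0\le i<b$, let $\sigma_i(z)$ be the segment, straight in the coordinate $\zeta$, from $z$ to $\alpha(z)$ if $i+a<b$, and from $z$ to $g^{-1}\alpha(z)$ otherwise. The arc $f^i(\sigma_i(z))$ runs from $f^i(z)$ to $f^{i'}(z)$, where $i'$ is the residue of $i+a$ modulo $b$. So these $b$ arcs form a cycle $\Gamma_z$ in $\C$. Let $I_z(w)$ be its winding number about $w$. Put
$$F(w)=\int I_z(w)\,|d\zeta(z)|^2,$$
where the integral is over $|\zeta(z)|\le C_1N$ and $C_1$ is a large constant. We estimate both sides of the identity
\begin{equation}\label{eq:tel}
\sum_{t=0}^{c-1}\big(F(x_{t+b})-F(x_t)\big)=\sum_{t=0}^{b-1}\big(F(x_{t+c})-F(x_t)\big).
\end{equation}

Let $t<c$. By (\ref{eq:univ}) for the index $k+1$, the map $f^t$ is almost affine at the scale $|v|$. If the arc $f^t([0,v])$ misses $\Gamma_z$, then $I_z(x_{t+b})=I_z(x_t)$. Suppose that it meets some $f^i(\sigma_i(z))$. Computing $V$ at the common point in two ways, we see that $(f^t)'(0)/(f^i)'(0)\to1$. Hence $x_t=f^i(z_0)$ and $x_{t+b}=f^i(g(z_0))$ with $z_0=O(r)$.

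Join these two points by the $f^i$-image of the $\zeta$-segment from $z_0$ to $g(z_0)$. By Lemma \ref{l:sep} and (\ref{eq:flat}), this arc has direction $1+o(1/N)$ in the coordinate $\zeta\circ(f^{i'})^{-1}$, for every piece $f^{i'}(\sigma_{i'}(z))$ which it meets. The pieces make an angle at least $\delta/(CN)$ with the horizontal, all on the same side. So all crossings have the same sign, determined by the sign of $\im A$. In particular the terms on the left of (\ref{eq:tel}) all have one sign.

If $t<Nb/2$, write $t=jb+i$ with $0\le i<b$. Then we may take $z_0=g^j(0)$. The set of $z$ for which $\sigma_i(z)$ crosses the segment from $z_0$ to $g(z_0)$ has $\zeta$-area $|\im A|+o(1)$. So the left side of (\ref{eq:tel}) has modulus at least $\delta Nb/4$.

On the right side, join $x_t$ to $x_{t+c}$ by the arc $f^t([0,x_c])$. By Lemma \ref{l:sep}, only boundedly many $i$ give pieces which can meet this arc. In each of the corresponding coordinates the arc has length $o(1)$ and the pieces have length $O(N)$. So crossings occur on a set of $z$ of $\zeta$-area $o(N)$. The right side is therefore $o(Nb)$, a contradiction.
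\end{proof}

\subsection{Proof of Proposition \ref{p:B}}

Apply Lemma \ref{l:plane} to $\alpha=f^{q_k}$, and let $m$ be an integer nearest to $\re A$. Then $|m|+1\le3N$ for large $k$. The near-translation $g^{-m}\circ\alpha$ moves $0$ by at most $(1/2+o(1))|v|$, and so does its inverse. One of these two maps is the forward iterate $f^n$ with $n=|q_k-mb|\ge1$. Hence $q_{k+2}\le n$, and
\begin{equation}\label{eq:quot}
q_{k+2}/q_{k+1}\le3|v_k|/|v_{k+1}|
\end{equation}
for all large $k$.

By Lemma \ref{l:sep}, the points $v_j$ with $j\le k$ and $|v_j|\le2|v_k|$ are $|v_k|/2$-separated. So $|v_{k+100}|\le|v_k|/2$ for large $k$, and $\sum_{j\ge k}|v_j|\le200|v_k|$.

Fix a large $k$. Every $t\ge0$ can be written as a finite sum
$$t=i+\sum_{j>k}m_jq_j,\qquad0\le i<q_{k+1},\quad0\le m_j\le q_{j+1}/q_j .$$
Apply the maps $f^{m_jq_j}$ to $0$, starting with the largest $j$. By Lemma \ref{l:straight}, $f^{q_j}$ moves the points of $B(0,1300|v_{j-1}|)$ by at most $2|v_j|$. By (\ref{eq:quot}) and induction, the block $f^{m_jq_j}$ moves the current point by at most $6|v_{j-1}|$, and the point stays in $\overline B(0,1200|v_{j-1}|)$. Therefore
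$$f^t(0)=f^i(z),\qquad|z|\le1200\,r .$$

Let $R=10^5$, and suppose that $f^t(0)\in B(0,Rr)$. By Lemma \ref{l:sep}, $f^i$ is a near-translation. By Lemma \ref{l:plane}, $f^i(0)$ is within $o(r)$ of the line $\mathbb Rv$. So for large $k$ the set $\omega(0)\cap B(0,Rr)$ lies within $1300\,r$ of this line. Thus $0$ is not a density point of $\omega(0)$. \qed

\section{Applications}\label{s:app}

By \cite{MSS} and \cite{MS}, Conjecture \ref{conj:lf} implies Conjecture \ref{conj:f}. So Theorem \ref{thm:main} gives the following.

\begin{coro}
Hyperbolic maps are open and dense in the space of rational functions of degree $d$, for every $d\ge2$.
\end{coro}

A polynomial is not a Latt\`es map. Moreover, $c$ belongs to a non-hyperbolic component of the interior of the Mandelbrot set if and only if $f_c$ carries an invariant line field on its Julia set \cite[Chapter 4]{mcm}. This proves Corollary \ref{coro:quadr}.

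Finally, we return to the setting and notation of \cite[Section 2]{L}. Let $f$ have a non-empty Fatou set, and let $(K_n)$ be a decreasing sequence of fundamental sets. Put $K_\infty=\bigcap K_n$, and write $K'=f^{-1}(K)\setminus K$. By \cite[Proposition 2.4]{L}, $f$ carries an invariant line field if the integrals below have a positive lower limit for one of the test functions $\psi$. Applying this to all subsequences of $(K_n)$, we obtain the following.

\begin{coro}
For every test function $\psi$ of \cite{L},
$$\lim_{n\to\infty}\int_{K_n'\setminus K_\infty'}|r_\psi(x)|\,|dx|^2=0 .$$
\end{coro}

\end{document}
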